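# Formality of modular sheaves on flag varieties: the exact range of characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Achar and Riche proved that the Bruhat-constructible derived category of a finite flag variety is formal in good characteristic, and they expected the same in bad characteristic. We prove that, for flag varieties of finite or affine type, formality holds *if and only if* the characteristic is good. In good characteristic it holds for all partial flag varieties as well. For a family of indefinite types including $E_{10}$, we show that formality fails in every positive characteristic.

## 1. Introduction

Fix a prime $\ell$. Let $\mathbb O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, let $\mathbb F$ be its residue field, and let $\mathbb E\in\{\mathbb O,\mathbb F\}$. All functors are $\mathbb E$-linear.

Let $A$ be a generalized Cartan matrix, with complex Kac–Moody group $G$, Weyl group $W$ and flag variety $\mathcal B=G/B$. A *partial flag variety* is $\mathcal X=G/P$, where $P$ is a standard parabolic subgroup with finite Weyl group. Let $D(\mathcal X)=D(\mathcal X,\mathbb E)$ be the bounded Bruhat-constructible derived category, with its usual dg enhancement. Let $\mathcal E_\lambda$ be the indecomposable parity sheaves [JMW], and let $\mathbf E$ be the graded category with morphism spaces $\operatorname{Hom}^\bullet(\mathcal E_\lambda,\mathcal E_{\lambda'})$.

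We call $D(\mathcal X)$ **formal** if its full dg subcategory on the $\mathcal E_\lambda$ is connected to $\mathbf E$ by quasi-isomorphisms that are the identity on objects. In that case $D(\mathcal X)$ is equivalent to the category $\operatorname{perf}(\mathbf E)$ of perfect dg modules.

The mixed derived category of [AR2] is $D^{\rm mix}(\mathcal X)=K^b\operatorname{Parity}(\mathcal X)$. It carries the shift $\{1\}$ of parity complexes and the Tate twist $\langle1\rangle=\{-1\}[1]$. For an autoequivalence $\sigma$, a functor $F$ is **$\sigma$-degrading** if it comes with an isomorphism $F\sigma\cong F$ inducing bijections
$$\bigoplus_{n\in\mathbb Z}\operatorname{Hom}(M,\sigma^nN)\xrightarrow{\ \sim\ }\operatorname{Hom}(FM,FN).$$
A **forgetful functor** is a triangulated $\langle1\rangle$-degrading functor $D^{\rm mix}(\mathcal X)\to D(\mathcal X)$ that sends each $\mathcal E_\lambda$ to $\mathcal E_\lambda$.

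### Previous results

In finite type, Riche, Soergel and Williamson [RSW] proved formality of $D(\mathcal B)$ for $\ell>2\dim\mathcal B+1$. For good $\ell$, Achar and Riche [AR2] proved formality, the existence of a forgetful functor, and Koszul self-duality of $D^{\rm mix}$. They expected formality for bad $\ell$ too [AR2, §1.4].

Self-duality has since been proved for all Kac–Moody groups and all fields [AMRW]. That theorem concerns only mixed categories, and the lack of a forgetful functor in general is raised in [Wi, Remark 3.10]. Bezrukavnikov and Riche described tilting sheaves on finite flag varieties in all characteristics, but left their relation to mixed sheaves in bad characteristic open [BR1, §1.7].

For affine flag varieties of reductive groups, Riche [Ri] constructed a forgetful functor under technical assumptions. His proof builds on [BR2], whose hypotheses include $\ell>n$ in type $B_n$, $\ell>19$ in type $E_7$, and $\ell>31$ in type $E_8$.

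### New results

Call $\ell$ **good for $A$** if it is good for every subdiagram of finite type. In affine type the bad primes are:

- none for $A_n^{(1)}$ and $A_2^{(2)}$;
- $2$ for the other classical types;
- $2,3$ for $G_2^{(1)},D_4^{(3)},F_4^{(1)},E_6^{(2)},E_6^{(1)},E_7^{(1)}$;
- $2,3,5$ for $E_8^{(1)}$.

Let $\check{\mathcal B}=\check B\backslash\check G$ be the Langlands dual flag variety. For a nonempty finite lower set $Y\subset W$ in the Bruhat order, let $\mathcal B_Y$ and $\check{\mathcal B}_Y$ be the corresponding unions of cells. Using topological K-theory, put
$$K_Y=K^0(\check{\mathcal B}_Y)\otimes\mathbb F,\qquad H_Y=H^*(\check{\mathcal B}_Y;\mathbb F).$$

**Theorem A.** *Let $A$ be of finite type or of affine type, twisted or untwisted. The following are equivalent.*

- **(a)** *$\ell$ is good for $A$.*
- **(b)** *$D(\mathcal B,\mathbb F)$ is formal.*
- **(c)** *There is a forgetful functor $D^{\rm mix}(\mathcal B,\mathbb F)\to D(\mathcal B,\mathbb F)$.*
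- **(d)** *$D(\mathcal X,\mathbb F)$ is formal for every partial flag variety $\mathcal X$ of $G$.*
- **(e)** *$K_Y\cong H_Y$ as $\mathbb F$-algebras, for every $Y$.*

*In finite type they are also equivalent to:*

- **(f)** *There exists some triangulated equivalence $D(\mathcal B,\mathbb F)\cong\operatorname{perf}(\mathbf E)$.*

*If $(A,\ell)\ne(A_2^{(2)},2)$, then $\mathbb F$ may be replaced by $\mathbb O$ in (b), (c) and (f).*

So the expectation of [AR2] fails in every bad case, starting with $\mathrm{Sp}_4$ in characteristic $2$. In the other direction, their theorem extends to all affine types with the optimal hypothesis.

For an irreducible simply laced root system $\Phi$, let $\Phi^{++}$ be the diagram obtained from the extended Dynkin diagram by joining a new vertex to the affine vertex by a simple edge. For example, $E_8^{++}=E_{10}$.

**Theorem B.** *For every generalized Cartan matrix, (b) $\Leftrightarrow$ (c) $\Leftrightarrow$ (d) $\Rightarrow$ (e) $\Rightarrow$ (a). If $A$ has type $\Phi^{++}$ with $\operatorname{rank}\Phi\ge3$, then (b)–(e) fail for every prime $\ell$.*

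The implications from (a) to (b), (c) and (f) in finite type are the results of [AR2], and the affine cases of (c) described above are due to [Ri]. Our proof recovers them. We do not treat $A_2^{(2)}$ over $\mathbb O$ for $\ell=2$, and we do not classify the indefinite types.

The main inputs are [AMRW] and the description of tilting sheaves by Eberhardt and Eteve [EE], which extends [BR1] and [Ta]. The strategy of comparing additive and multiplicative Soergel theory comes from [AR1] and [Ri].

## 2. Degrading functors

We use the following facts from [AR2, §§3–4] and [AR1, Appendix B]. Both $D(\mathcal X)$ and $D^{\rm mix}(\mathcal X)$ have perverse t-structures, with objects $\Delta_\lambda,\nabla_\lambda,\mathrm{IC}_\lambda$ and indecomposable tilting objects $\mathcal T_\lambda$. We mark the mixed ones by "mix". Tilting objects have no nonzero morphisms of nonzero degree between them, and
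$$D^{\rm mix}(\mathcal X)\cong K^b\operatorname{Tilt}^{\rm mix}(\mathcal X),\qquad D(\mathcal X)\cong K^b\operatorname{Tilt}(\mathcal X).$$
By the same vanishing, the dg enhancement of $D(\mathcal X)$ is quasi-equivalent to the dg category of bounded complexes of tilting sheaves.

We also use that a graded module-finite $\mathbb E$-algebra with local degree-zero part is local. See [GG], and reduce to $\mathbb F$ when $\mathbb E=\mathbb O$. Hence degrading functors send indecomposable parity or tilting objects to indecomposable objects.

The next three lemmas adapt arguments of [AR2, §5]. Let $\mathcal X,\mathcal X'$ be partial flag varieties, possibly of different groups, whose cells are indexed by the same poset and have the same dimensions $d_\lambda$.

**Lemma 2.1.** *Let $F:D^{\rm mix}(\mathcal X')\to D(\mathcal X)$ be triangulated and $\sigma$-degrading, where $\sigma=\{1\}$ or $\langle1\rangle$. Let $(M_\lambda)$ be the family $(\mathcal E_\lambda)$ or $(\mathcal T^{\rm mix}_\lambda)$. Suppose that $FM_\lambda$ is supported on the closure of the cell $\lambda$ and restricts to $\mathbb E[d_\lambda]$ on that cell. Then $F\Delta_\lambda^{\rm mix}\cong\Delta_\lambda$ and $F\nabla_\lambda^{\rm mix}\cong\nabla_\lambda$.*

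*Proof.* The $\sigma^nM_{\lambda'}$ with $\lambda'<\lambda$ generate the subcategory $D^{\rm mix}_{<\lambda}$ of objects supported on smaller cells. Their images generate $D_{<\lambda}$.

Apply $F$ to the triangle $\Delta^{\rm mix}_\lambda\to M_\lambda\to N\to$ with $N\in D^{\rm mix}_{<\lambda}$. In the resulting triangle the third term lies in $D_{<\lambda}$, and the first is left orthogonal to $D_{<\lambda}$. It is therefore the open–closed triangle of $FM_\lambda$, whose first term is $\Delta_\lambda$. The argument for $\nabla_\lambda$ is dual. ∎

Parity complexes are equivalent to finitely generated graded projective $\mathbf E$-modules. Taking total complexes gives a triangulated functor
$$\operatorname{Tot}:D^{\rm mix}(\mathcal X)\to\operatorname{perf}(\mathbf E)$$
that sends the $\mathcal E_\lambda$ to the representable modules. The Hom complex between total complexes is the total complex of the bigraded Hom complex, so $\operatorname{Tot}$ is $\langle1\rangle$-degrading.

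**Lemma 2.2.** *If $D(\mathcal X)$ is formal, a forgetful functor exists. Every forgetful functor is t-exact and sends $\Delta^{\rm mix}_\lambda,\nabla^{\rm mix}_\lambda,\mathrm{IC}^{\rm mix}_\lambda,\mathcal T^{\rm mix}_\lambda$ to their ordinary counterparts.*

*Proof.* For the first claim, compose $\operatorname{Tot}$ with $\operatorname{perf}(\mathbf E)\cong D(\mathcal X)$.

For the second, Lemma 2.1 handles $\Delta$ and $\nabla$. This gives t-exactness by [AR2, Proposition 3.4]. The object $\mathrm{IC}_\lambda$ is the image of a generator of $\operatorname{Hom}(\Delta_\lambda,\nabla_\lambda)$, so it is preserved. The image of $\mathcal T_\lambda^{\rm mix}$ is an indecomposable tilting object with the support of $\mathcal T_\lambda$. ∎

**Lemma 2.3.** *Let $(\mathcal A,\sigma)$ be one of the pairs $(\operatorname{Parity}(\mathcal X'),\{1\})$ and $(\operatorname{Tilt}^{\rm mix}(\mathcal X'),\langle1\rangle)$. Suppose that a $\sigma$-degrading functor $F:\mathcal A\to\operatorname{Tilt}(\mathcal X)$ sends the indecomposable object labelled $\lambda$ to $\mathcal T_\lambda$ for all $\lambda$. Then $D(\mathcal X)$ is formal.*

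*Proof.* Passing to homotopy categories gives $F:D^{\rm mix}(\mathcal X')\to D(\mathcal X)$, to which Lemma 2.1 applies. Let $(\mathcal A',\tau)$ be the other pair, with indecomposable objects $N_\lambda$. Since $\sigma\tau=[1]$, we have $F\tau\cong[1]F$.

By [AR2, Remark 2.7 and Lemma 3.17], $N_\lambda$ is an iterated extension of objects $\tau^n\Delta^{\rm mix}_{\lambda'}$ with $n\equiv d_\lambda-d_{\lambda'}\pmod 2$. The same holds with $\nabla$ in place of $\Delta$. Thus $FN_\lambda$ is a parity complex. Moreover,
$$\operatorname{Hom}(N_\lambda,\sigma^jN_{\lambda'}[i])=\operatorname{Hom}(N_\lambda,\tau^{-j}N_{\lambda'}[i+j])=0\quad\text{unless } i=-j.\tag{1}$$
Taking $i=0$ gives $\operatorname{End}(FN_\lambda)=\operatorname{End}(N_\lambda)$, so $FN_\lambda\cong\mathcal E_\lambda$.

Represent each $N_\lambda$ by a complex over $\mathcal A$. The Hom complexes between the complexes $FN_\lambda$ then have a second grading by $j$, compatible with composition. By (1), the $j$-th summand has cohomology only in degree $-j$. Canonically truncating this summand to degrees $\le-j$, for every $j$, gives a dg subcategory. It maps quasi-isomorphically both to the original dg category and to its cohomology. ∎

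**Proposition 2.4.** *Conditions (b), (c) and (d) are equivalent for every $A$.*

*Proof.* Only (c) $\Rightarrow$ (d) remains. Let $\pi:\mathcal B\to\mathcal X=G/P$ be the projection, of relative dimension $d$.

A finite closed union of cells of $\mathcal X$ is simply connected and has no odd cohomology. Over it, $\pi_*\mathbb F$ therefore splits as a sum of shifted constant sheaves. By the projection formula,
$$\pi_*\pi^*\cong\bigoplus_{u\in W_P}\{-2|u|\},$$
where $|u|$ is the length and the adjunction unit is the summand $u=e$. This holds in $D$, where $\{1\}$ is the ordinary shift. Hence it holds on parity complexes and in $D^{\rm mix}$, where $\{-2n\}=\langle2n\rangle[-2n]$.

It follows that, in both settings, $\pi^*\{d\}$ is bijective on $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between perverse sheaves. It is t-exact and sends simple objects to simple objects [AR2, Corollaries 3.9 and 3.10]. So it identifies perverse sheaves on $\mathcal X$ with the Serre subcategory generated by the $\mathrm{IC}_w$, or the $\mathrm{IC}^{\rm mix}_w\langle n\rangle$, with $w$ maximal in $wW_P$.

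By Lemma 2.2, a forgetful functor for $\mathcal B$ restricts to an exact functor from mixed to ordinary perverse sheaves on $\mathcal X$. The restriction preserves simple objects and is degrading on $\operatorname{Hom}$ and $\operatorname{Ext}^1$.

Now $\Delta_\lambda$ is the projective cover of $\mathrm{IC}_\lambda$ among objects supported on the closure of the cell $\lambda$. This property is tested by $\operatorname{Hom}$ and $\operatorname{Ext}^1$ into simple objects. So the restricted functor preserves standard objects, and dually costandard objects. It therefore sends $\mathcal T^{\rm mix}_\lambda$ to $\mathcal T_\lambda$, and Lemma 2.3 applies. ∎

## 3. Bott–Samelson categories and base change

### 3.1. A base change lemma

A **$W$-domain** is a noetherian domain $Q$ equipped with:

- an action of $W$, not necessarily faithful;
- an invariant ring homomorphism $Q\to\mathbb E$, called the augmentation;
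- for each simple reflection $s$, a nonzero principal ideal $a_sQ$ containing $f-sf$ for all $f\in Q$.

A morphism $Q\to Q'$ is an equivariant ring homomorphism that respects augmentations and sends $a_s$ to a generator of $a'_sQ'$.

For $x\in W$, let $Q_x$ be the right module $Q$, with left action through $x^{-1}$. Define
$$\mathsf B_s=\{(f,g)\in Q_e\oplus Q_s:\ f\equiv g \bmod a_s\},\qquad \mathsf B_{\underline w}=\mathsf B_{s_1}\otimes_Q\cdots\otimes_Q\mathsf B_{s_n}$$
for a word $\underline w=(s_1,\dots,s_n)$. These are free right modules, because $\mathsf B_s$ has the basis $(1,1),(0,a_s)$.

Let $Q_{\rm loc}$ be obtained by inverting all $x(a_s)$. Expanding the tensor product gives
$$\mathsf B_{\underline w}\otimes_QQ_{\rm loc}=\bigoplus_{x\in W}\mathsf B^x_{\underline w}.$$
Here $\mathsf B^x_{\underline w}$ is free of rank $n_x(\underline w)$, the number of subexpressions of $\underline w$ with product $x$.

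Following Abe [Ab], let $\mathcal H(Q)$ be the category whose objects are words and whose morphisms are the right $Q$-linear maps $\mathsf B_{\underline v}\to\mathsf B_{\underline w}$ preserving these decompositions. They form a $Q$-module of rank
$$r(\underline v,\underline w)=\sum_xn_x(\underline v)\,n_x(\underline w).$$
They are bimodule maps, and if $W$ acts faithfully they are all the bimodule maps.

Let $\overline{\mathcal H}(Q)=\mathcal H(Q)\otimes_Q\mathbb E$, with the tensor product taken on morphism modules. Call $Q$ **split** if each morphism module is a direct summand of the module $\operatorname{Hom}_{-Q}(\mathsf B_{\underline v},\mathsf B_{\underline w})$ of all right-linear maps.

**Lemma 3.1.** *Let $Q\to Q'$ be a morphism of $W$-domains.*

1. *If $Q$ is split, then $\mathcal H(Q)\otimes_QQ'=\mathcal H(Q')$. In particular $\overline{\mathcal H}(Q)=\overline{\mathcal H}(Q')$.*
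2. *If $Q'$ is split and is free over $Q$, then $Q$ is split.*

*Proof.* The basis of $\mathsf B_s$ shows that $\mathsf B_{\underline w}(Q)\otimes_QQ'=\mathsf B_{\underline w}(Q')$, compatibly with the decompositions.

(1) The base change of a morphism module is a direct summand of $\operatorname{Hom}_{-Q'}(\mathsf B_{\underline v},\mathsf B_{\underline w})$ of rank $r(\underline v,\underline w)$. It is contained in the morphism module of $\mathcal H(Q')$, which has the same rank. The quotient is torsion and embeds in a projective module, so it is zero.

(2) The morphism module is the kernel of
$$\operatorname{Hom}_{-Q}(\mathsf B_{\underline v},\mathsf B_{\underline w})\to\bigoplus_{x\ne y}\operatorname{Hom}_{-Q_{\rm loc}}(\mathsf B^x_{\underline v},\mathsf B^y_{\underline w}),$$
so it commutes with flat base change. The quotient by this kernel is finitely generated and becomes projective over $Q'$. It is projective by faithfully flat descent. ∎

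### 3.2. The two geometric examples

Flag varieties do not depend on the choice of root datum. From now on, roots are those of $\check G$. We take the character lattice $X$ of $\check T$ to have a basis consisting of the simple roots $\alpha_s$ and of elements $\varpi_s$ with $\langle\varpi_s,\alpha_t^\vee\rangle=\delta_{st}$. The simple roots are then independent, and all simple roots and coroots are primitive. So the hypotheses of [EE] and [AMRW] hold, even for $\ell=2$.

Consider the following $W$-domains, with their usual augmentations:
$$R=\mathbb Z[X],\quad a_s=1-e^{\alpha_s};\qquad\qquad S=\operatorname{Sym}_{\mathbb O}(\mathbb O\otimes X),\quad a_s=\alpha_s.$$
The group $W$ acts faithfully on both. For $Q=R$ or $S$, the ring $Q$ is free over $Q^s$, with basis $1,e^{\varpi_s}$ or $1,\varpi_s$ respectively. Hence $\mathsf B_s\cong Q\otimes_{Q^s}Q$.

Let $\Sigma_{\underline w}\to\check{\mathcal B}$ be the Bott–Samelson variety. The projective bundle formula gives
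$$K_{\check T}(\Sigma_{\underline w})=\mathsf B_{\underline w}(R),\qquad H^*_{\check T}(\Sigma_{\underline w};\mathbb O)=\mathsf B_{\underline w}(S),\tag{2}$$
where K-theory is equivariant for the compact torus. Under localization, $\mathsf B^x_{\underline w}$ is the contribution of the fixed points lying over $x$.

**Proposition 3.2.** *$R$ is split, and there is a fully faithful functor $\overline{\mathcal H}(R)\to\operatorname{Tilt}(\mathcal B)$, $\underline w\mapsto\mathcal T_{\underline w}$. If $\underline w$ is a reduced word for $w$, then $\mathcal T_{\underline w}$ is the sum of $\mathcal T_w$ and of objects $\mathcal T_v$ with $v<w$.*

*Proof.* Let $p:G/U\to\mathcal B$ be the usual torus bundle. The fundamental group of its fibre is $X$. Let $\hat\Delta_w$ and $\hat\nabla_w$ be the $!$- and $*$-extensions of the suitably shifted universal rank-one $R$-local system on the preimage of the cell $w$.

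We use the following results of [EE, §6, in particular Theorem 6.26 and Corollary 6.27]. The convolutions $\hat{\mathcal T}_{\underline w}=\hat{\mathcal T}_{s_1}*\cdots*\hat{\mathcal T}_{s_n}$ of the monodromic tilting sheaves attached to simple reflections have $\hat\Delta$- and $\hat\nabla$-filtrations. There is an exact monoidal functor $\mathbb V$ to the derived category of $R$-bimodules with $\mathbb V\hat{\mathcal T}_s=\mathsf B_s$ and $\mathbb V\hat\nabla_x\cong R_x$. It identifies $\operatorname{Hom}(\hat{\mathcal T}_{\underline v},\hat{\mathcal T}_{\underline w})$ with the module of bimodule maps $\mathsf B_{\underline v}\to\mathsf B_{\underline w}$.

Locally on $\mathcal B$, a monodromic sheaf is a sheaf of $R$-modules, and a shift of $p_!$ is the functor $-\otimes^L_R\mathbb Z$. Since $\mathbb Z$ is a perfect $R$-module, this functor commutes with both kinds of extension from cells. Followed by extension of scalars to $\mathbb E$, it sends $\hat\Delta_w,\hat\nabla_w$ to $\Delta_w,\nabla_w$. It therefore sends $\hat{\mathcal T}_{\underline w}$ to a tilting sheaf $\mathcal T_{\underline w}$. The claim about reduced words follows by considering supports and the open cell.

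The group $\operatorname{Hom}(\hat\Delta_v,\hat\nabla_w[i])$ is $R$ if $v=w$ and $i=0$, and is zero otherwise. The same holds on $\mathcal B$ with $\mathbb E$ in place of $R$. Induction along the filtrations gives
$$\operatorname{Hom}(\hat{\mathcal T}_{\underline v},\hat{\mathcal T}_{\underline w})\otimes_R\mathbb E\cong\operatorname{Hom}(\mathcal T_{\underline v},\mathcal T_{\underline w}).$$

It remains to show that $R$ is split. The extension $R^s\subset R$ is free and monogenic, hence Frobenius, so $\operatorname{Hom}_{-R}(\mathsf B_s,R)\cong\mathsf B_s$. Thus $\operatorname{Hom}_{-R}(\mathsf B_{\underline v},\mathsf B_{\underline w})\cong\mathsf B_{\underline u}$, where $\underline u$ is $\underline w$ followed by the reverse of $\underline v$. Bimodule maps correspond to the elements $b$ with $fb=bf$ for all $f\in R$.

Apply $\mathbb V$ to the $\hat\nabla$-filtration of $\hat{\mathcal T}_{\underline u}$, which begins with the terms $\hat\nabla_e$. We obtain a sub-bimodule $R_e^{\oplus n}\subset\mathsf B_{\underline u}$ whose quotient is filtered by bimodules $R_x$ with $x\ne e$. This sub-bimodule is exactly the set of those $b$, and the quotient is free as a right module. ∎

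Let $\check{\mathcal E}_{\underline w}$ be the direct image of $\mathbb E[\dim\Sigma_{\underline w}]$ under $\Sigma_{\underline w}\to\check{\mathcal B}$.

**Proposition 3.3.** *$S$ is split, and $\overline{\mathcal H}(S)$ is isomorphic to the category with morphism modules $\operatorname{Hom}^\bullet(\check{\mathcal E}_{\underline v},\check{\mathcal E}_{\underline w})$.*

*Proof.* Let $M$ be the $\check T$-equivariant version of this module, with coefficients in $\mathbb O$. By parity vanishing [JMW, Proposition 2.6], $M$ is free over $S$, and $M\otimes_S\mathbb E$ is the nonequivariant module. Its rank is $r(\underline v,\underline w)$, because the stalk and costalk of $\check{\mathcal E}_{\underline w}$ at $x$ have total rank $n_x(\underline w)$.

By (2), equivariant cohomology gives a map $M\to\operatorname{Hom}_{-S}(\mathsf B_{\underline v},\mathsf B_{\underline w})$ whose image consists of bimodule maps. Over a field, cohomology is faithful on parity complexes on Kac–Moody flag varieties [ARd, Theorem 4.1]. So this map is injective after applying $-\otimes_S\mathbb F$. By graded Nakayama it is split injective. Comparing ranks as in Lemma 3.1(1) shows that its image is the whole morphism module. ∎

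## 4. Formality in good characteristic

**Proposition 4.1.** *Let $A$ be of finite or affine type and let $\ell$ be good for $A$. If $(A,\ell)=(A_2^{(2)},2)$, assume $\mathbb E=\mathbb F$. Then there is an isomorphism $\overline{\mathcal H}(S)\cong\overline{\mathcal H}(R)$ that is the identity on objects.*

This proves (a) $\Rightarrow$ (b), also over $\mathbb O$ in the stated cases. Indeed, by Propositions 3.2 and 3.3, the rule $\check{\mathcal E}_{\underline w}\{n\}\mapsto\mathcal T_{\underline w}$ extends to sums and summands. It defines a $\{1\}$-degrading functor $\operatorname{Parity}(\check{\mathcal B})\to\operatorname{Tilt}(\mathcal B)$. This functor preserves indecomposability, so by induction on the Bruhat order it sends $\check{\mathcal E}_w$ to $\mathcal T_w$. Now apply Lemma 2.3.

### 4.1. Proof when $(A,\ell)\ne(A_2^{(2)},2)$

Let $X_0\subset X$ be the root lattice. Put $\bar X_0=X_0$ in finite type. In affine type put $\bar X_0=X_0/\mathbb Z\delta$, where $\delta$ is the primitive imaginary root.

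The images of the real roots in $\bar X_0$ form a finite root system $\Psi$, possibly nonreduced, and $W$ acts through its Weyl group [Ka1, Chapter 6]. By inspection of the diagrams, $\Psi$ has the type of a subdiagram, unless it is $BC_n$. For $BC_n$ with $n\ge2$ there is a subdiagram $B_2$, and $BC_1$ occurs only for $A_2^{(2)}$. Hence $\ell$ is good for $\Psi$, and $\ell\ne2$ if $\Psi$ is nonreduced.

We embed $\bar X_0$ in a $W$-lattice $L$ containing a finite $W$-stable set $\Omega$ such that
$$\theta:L^*\to L,\qquad\xi\mapsto\sum_{\omega\in\Omega}\langle\xi,\omega\rangle\,\omega$$
is invertible over $\mathbb O$. It suffices to do this for each irreducible component.

- In type $A_{n-1}$, take $L=\mathbb Z^n$ and $\Omega=\{\epsilon_i\}$.
- In types $B_n,C_n,BC_n,D_n$, take $L=\mathbb Z^n$ and $\Omega=\{\pm\epsilon_i\}$. Then $\theta=2$.
- In types $G_2,F_4,E_6,E_7,E_8$, take the root lattice and the set of short roots. The short roots span the lattice and form a system of type $A_2,D_4,E_6,E_7,E_8$ respectively. The composite of $\theta$ with the Cartan form $L\to L^*$ of that system is twice its Coxeter number. This is $6,12,24,36,60$ respectively, a unit in $\mathbb O$.

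Let $\hat R$ and $\hat S$ be the completions of $\mathbb O[L]$ and $\operatorname{Sym}(\mathbb O\otimes L)$ at the kernels of their augmentations to $\mathbb O$. They are power series rings over $\mathbb O$. They are $W$-domains, with $a_s=1-e^{\alpha_s}$ and $a_s=\alpha_s$ respectively. Define an equivariant homomorphism
$$\hat S\to\hat R,\qquad\lambda\mapsto\sum_{\omega\in\Omega}\langle\theta^{-1}\lambda,\omega\rangle\,(e^\omega-1)\quad(\lambda\in L).$$
Its linear part is the identity of $\mathbb O\otimes L$, so it is an isomorphism. An equivariant logarithm of this kind is used in [AR1].

Each simple coroot takes a value prime to $\ell$ on $L$. For odd $\ell$ use $\alpha_s$, and for $\ell=2$ only type $A$ occurs. It follows that, in both rings, the elements $f-sf$ generate the ideal $(a_s)$. So our isomorphism is one of $W$-domains.

We now have morphisms of $W$-domains
$$R\leftarrow\mathbb Z[X_0]\to\hat R\cong\hat S\leftarrow\operatorname{Sym}(\mathbb O\otimes X_0)\to S.$$
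The two outer arrows are free ring extensions. Their sources are split, by Propositions 3.2 and 3.3 and Lemma 3.1(2). By Lemma 3.1(1), every arrow induces an isomorphism on $\overline{\mathcal H}$. ∎

### 4.2. Proof for $A_2^{(2)}$ in characteristic 2

Here we compare $R$ and $S$ through a common finite-dimensional algebra. Write $X=X^W\oplus\mathbb Z\varpi_s\oplus\mathbb Z\varpi_t$, with the reflections labelled so that
$$s\varpi_s\equiv4\varpi_t-\varpi_s,\qquad t\varpi_t\equiv\varpi_s-\varpi_t\pmod{X^W}.$$
For $u\in\{s,t\}$ we have $R^u=\mathbb Z[X^u][e^{\varpi_u}+e^{u\varpi_u}]$ and $S^u=\operatorname{Sym}(\mathbb O\otimes X^u)[\varpi_u\cdot u\varpi_u]$.

Let $C=\mathbb F[x,y]/(x^2,y^4)$. Map $R$ and $S$ to $C$ by the augmentation on $X^W$ and by
$$e^{\varpi_t}\mapsto1+y,\quad e^{\varpi_s}\mapsto(1+y)(1+y+x);\qquad\qquad\varpi_t\mapsto y,\quad\varpi_s\mapsto x.$$
Then
$$e^{\varpi_s}+e^{s\varpi_s}\mapsto0,\qquad e^{\varpi_t}+e^{t\varpi_t}\mapsto x,\qquad\varpi_s\cdot s\varpi_s\mapsto0,\qquad\varpi_t\cdot t\varpi_t\mapsto y^2+xy.$$
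So for both $Q=R$ and $Q=S$, the images of $Q$, $Q^s$ and $Q^t$ span, respectively, $C$ and its subalgebras
$$C_s=\mathbb F[y],\qquad C_t=\mathbb F[x,\,y^2+xy].$$
Both subalgebras have dimension $4$. The surjection $Q\otimes_{Q^u}C_u\to C$ is thus a map between spaces of dimension $8$, and is bijective. Consequently
$$\mathsf B_u(Q)\otimes_QC=C\otimes_{C_u}C=:\mathsf b_u$$
does not depend on $Q$.

Since $R$ and $S$ are split, $\mathcal H(R)\otimes_RC$ and $\mathcal H(S)\otimes_SC$ are monoidal subcategories of $C$-bimodules. They have the same objects, and their morphism spaces have the same dimensions $8\,r(\underline v,\underline w)$. It suffices to show that the first contains the second.

As $st$ has infinite order, the double leaves basis [Li, Ab] involves no braid morphisms. So $\mathcal H(S)$ is generated, as a linear monoidal category, by morphisms among $S$, $\mathsf B_u$ and $\mathsf B_u\otimes\mathsf B_u$, for one $u$ at a time. Since $\mathsf B_u(R)\otimes_R\mathsf B_u(R)\cong\mathsf B_u(R)^{\oplus2}$, we need only check that all bimodule maps among $C$ and $\mathsf b_u$ come from $\mathcal H(R)\otimes_RC$.

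Let $p,p'\in C$ be the images of $e^{\varpi_u},e^{u\varpi_u}$. Then $\mathsf b_u=C[z]/((z-p)(z-p'))$, where $z=p\otimes1$. The annihilator of $z-p$ is generated by $z-p'$. Hence the maps in question are generated by the left and right actions of $C$, the multiplication $\mathsf b_u\to C$, and the map $C\to\mathsf b_u$ sending $1$ to $z-p'$. The same formulas define bimodule maps over $R$. ∎

## 5. The obstruction

From now on we halve cohomological degrees. The spaces below have only even cells. So their K-theory has a multiplicative decreasing filtration $F^\bullet$ whose associated graded ring is their cohomology [AH]. In particular $\operatorname{gr}K_Y=H_Y$, and both algebras are local of dimension $|Y|$.

### 5.1. Centres

Put $\mathcal T_Y=\bigoplus_{w\in Y}\mathcal T_w$, and define $\mathcal T_Y^{\rm mix}$ likewise. Let
$$\Gamma_Y=\operatorname{End}(\mathcal T_Y),\qquad\Gamma_Y^{\rm mix}=\bigoplus_n\operatorname{Hom}(\mathcal T_Y^{\rm mix},\mathcal T_Y^{\rm mix}\langle n\rangle).$$
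Over $\mathbb O$ these algebras are free, and they reduce to the corresponding algebras over $\mathbb F$ ([AR1, Proposition B.3], [AR2, Proposition 3.14]).

**Proposition 5.1.** *Let $A$ be arbitrary and $\mathbb E=\mathbb F$. Then $Z(\Gamma_Y)\cong K_Y$, and $H_Y$ embeds as a subalgebra of $Z(\Gamma_Y^{\rm mix})$. Hence, if the two centres are isomorphic, then $K_Y\cong H_Y$.*

*Proof.* Choose a reduced word $\underline w$ for each $w\in Y$. The fundamental classes of the $\Sigma_{\underline w}$ map to a basis of the homology of $\check{\mathcal B}_Y$. So the first of the maps
$$H_Y\to\prod_{w\in Y}H^*(\Sigma_{\underline w};\mathbb F),\qquad K_Y\to\prod_{w\in Y}K^0(\Sigma_{\underline w})\otimes\mathbb F\tag{3}$$
is injective. The second is injective because the first is its associated graded.

By [AMRW, Theorem 1.2], there is an equivalence $D^{\rm mix}(\mathcal B)\cong D^{\rm mix}(\check{\mathcal B})$ that intertwines $\langle1\rangle$ with $\{1\}$ and sends $\mathcal T_w^{\rm mix}$ to $\check{\mathcal E}_w$. Thus $\Gamma_Y^{\rm mix}$ is the Ext algebra of $\bigoplus_{w\in Y}\check{\mathcal E}_w$. Cup product maps $H_Y$ to its centre. This map is injective by (3), since each $\check{\mathcal E}_{\underline w}$ is a sum of shifts of the $\check{\mathcal E}_v$ with $v\in Y$.

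Next, $K_{\check T}(\check{\mathcal B}_Y)$ is free over $R$ and specializes to $K_Y$. A class $\xi$ in it acts on each $\mathsf B_{\underline w}(R)$ through (2). On $\mathsf B^x_{\underline w}$ it acts by the scalar $\xi|_x$. So it defines a morphism of $\mathcal H(R)$ commuting with all morphisms between these objects. The $\mathcal T_{\underline w}$ generate $\operatorname{Tilt}(\mathcal B_Y)$ under sums and summands. Proposition 3.2 therefore gives a homomorphism $K_Y\to Z(\Gamma_Y)$, which is injective by (3).

It remains to prove $\dim Z(\Gamma_Y)\le|Y|$. The simple object $\mathrm{IC}_e$ occurs once in each $\Delta_w$ and each $\nabla_w$, and it is the socle of $\Delta_w$. This is [BBM, §2.1], whose proof works for any field and any Kac–Moody group; compare [AR2, Lemma 4.9]. Let $\mathcal P$ be the projective cover of $\mathrm{IC}_e$ on $\mathcal B_Y$. Reciprocity gives
$$\dim\operatorname{End}(\mathcal P)=\sum_{w\in Y}[\nabla_w:\mathrm{IC}_e]\,[\Delta_w:\mathrm{IC}_e]=|Y|.$$

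An element $c\in Z(\Gamma_Y)$ acts on the identity functor of $K^b\operatorname{Tilt}(\mathcal B_Y)=D(\mathcal B_Y)$. If it acts by zero on $\mathcal P$, then it acts by zero on $\operatorname{Hom}(\mathcal P,\mathcal T_Y)$. Its image in $\mathcal T_Y$ then has no composition factor $\mathrm{IC}_e$. But the socle of $\mathcal T_Y$ is a sum of copies of $\mathrm{IC}_e$, so $c=0$. Hence $Z(\Gamma_Y)$ embeds in $\operatorname{End}(\mathcal P)$. ∎

**Proof of (c) $\Rightarrow$ (e), over $\mathbb F$ or $\mathbb O$.** By Lemma 2.2, a forgetful functor gives $\Gamma^{\rm mix}_Y\cong\Gamma_Y$. Reduce to $\mathbb F$ and apply Proposition 5.1. ∎

**Proof that (f) implies $K_W\cong H_W$, over $\mathbb F$ or $\mathbb O$.** The object $\operatorname{Tot}(\mathcal T_W^{\rm mix})$ generates $\operatorname{perf}(\mathbf E)$. It has no endomorphisms of nonzero degree, and its endomorphism algebra is $\Gamma_W^{\rm mix}$. On the other hand, $D(\mathcal B)\cong\operatorname{perf}(\Gamma_W)$.

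So (f) yields a tilting complex over $\Gamma_W$ with endomorphism algebra $\Gamma_W^{\rm mix}$. If $\mathbb E=\mathbb O$, its reduction to $\mathbb F$ is again such a tilting complex, because both algebras are $\mathbb O$-free. By Rickard's theorem the two $\mathbb F$-algebras have isomorphic centres [Rk, Theorem 6.4 and Proposition 9.2]. Apply Proposition 5.1. ∎

### 5.2. Bad primes

**Proposition 5.2.** *If $A$ has finite type and $\ell$ is bad, then $K_W\not\cong H_W$.*

*Proof.* Write $K=K_W$ and $H=H_W$, and suppose $K\cong H$. Let $r$ be the rank. The algebra $K$ is generated by the $r$ fundamental line bundles [KK, §4]. So $\dim H_+/H_+^2\le r=\dim H_1$, and $H$ is generated in degree one.

By [De], $\ell$ is therefore not a torsion prime of the simply connected form of $\check G$. For simply connected simple groups, the only bad primes that are not torsion primes are $2$ in type $C_n$ with $n\ge2$, and $3$ in type $G_2$. So $\check G$ has a factor of one of these types, with the corresponding $\ell$.

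Since $H$ is generated in degree one, $F^\bullet K$ is the filtration by powers of the maximal ideal. After composing with a graded automorphism of $H$, we may thus assume that our isomorphism induces the identity on associated graded algebras. Consequently:

> $(*)$ Every $c\in H_1$ with $c^2=0$ has a lift $\tilde c\in F^1K$ with $\tilde c^{\,2}=0$.

*Type $C_n$, $\ell=2$.* Take $c=\epsilon_1+\dots+\epsilon_n$. Then $c^2=\sum\epsilon_i^2=0$. Restrict $\tilde c$ to the flag variety of the Levi subgroup of type $C_2$. There, $c$ is the pullback of the hyperplane class of the Lagrangian Grassmannian, which is a quadric threefold.

Let $h$ be the K-theory class of a hyperplane section of the quadric. A suitable linear section of codimension two is a union of two lines meeting in a point, so
$$h^2=2[\mathcal O_{\rm line}]-[\mathcal O_{\rm point}].$$
Modulo $2$, the pullback of $h^2$ therefore lies in $F^3\smallsetminus F^4$. Write $\tilde c=h+v$ with $v\in F^2$. Then $\tilde c^{\,2}=h^2+v^2\ne0$, contradicting $(*)$.

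*Type $G_2$, $\ell=3$.* Property $(*)$ passes to each simple factor by restriction, so assume that the type is $G_2$. The exponentials of the short roots are $x^{\pm1},y^{\pm1},z^{\pm1}$, with $xyz=1$. Write $K=\mathbb F[[x-1,y-1]]/J$, and let $\mathfrak m$ be the maximal ideal of the power series ring. The seven-dimensional representation gives a trivial bundle, so $J$ contains
$$f=x+x^{-1}+y+y^{-1}+z+z^{-1}-6.$$
The leading form of $f$ is $2(x-y)^2$. Hence $(*)$ provides $\tilde c\in\mathfrak m\smallsetminus\mathfrak m^2$ with $\tilde c^{\,2}\in J$.

The graded pieces of $H$ have dimensions $1,2,2,2,2,2,1$. So the ideals $(f)+\mathfrak m^6\subset J+\mathfrak m^6$ both have colength $11$, and they are equal. It follows that $f\equiv u\tilde c^{\,2}\pmod{\mathfrak m^6}$ for a unit $u$. The partial derivatives of $f$ then lie in $(\tilde c)+\mathfrak m^5$, an ideal of colength $5$. However,
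$$x\,\partial_xf=(x-z)\bigl(1+(xz)^{-1}\bigr),\qquad y\,\partial_yf=(y-z)\bigl(1+(yz)^{-1}\bigr).$$
These generate the ideal $(x-z,\,y-z)$, whose quotient ring $\mathbb F[z]/(z^3-1)$ has dimension $3$. This is a contradiction. ∎

Taking $Y$ to be a finite standard parabolic subgroup of $W$, we get (e) $\Rightarrow$ (a) for every $A$. We also get (f) $\Rightarrow$ (a) in finite type. Since (b) implies (f), this completes the proof of Theorem A and of the first assertion of Theorem B.

## 6. Overextended types

Let $A$ have type $\Phi^{++}$ with $\operatorname{rank}\Phi\ge3$. The diagram contains $D_4$, so (e) fails for $\ell=2$. Assume from now on that $\ell$ is odd. Let $Y$ be the set of elements of length at most $\ell+1$, and let $\mathfrak m$ be the maximal ideal of $K_Y$.

We will find an element of $\mathfrak m^2$ whose leading term is not in $(H_Y)_+^2$. Since $\operatorname{gr}(\mathfrak m^2)\supset(H_Y)_+^2$, this gives $\dim\mathfrak m^2>\dim(H_Y)_+^2$. Hence $K_Y\not\cong H_Y$, which proves Theorem B.

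The matrix $A=(a_{ij})$ is symmetric and nondegenerate. Let $\Lambda=\bigoplus_i\mathbb Z\varpi_i$ be the weight lattice. It contains the roots $\alpha_i=\sum_ja_{ij}\varpi_j$, and its invariant form satisfies $(\varpi_i,\alpha_j)=\delta_{ij}$. Let
$$\chi:\operatorname{Sym}\Lambda\to H^*(\check{\mathcal B};\mathbb Z)$$
be the characteristic map. Put $H=H^*(\check{\mathcal B};\mathbb F)$. Let $C\subset H$ and $I$ be the image and the kernel of $\chi\otimes\mathbb F$.

We use the following standard facts [Ku, Chapter XI]. The group $W$ and the divided difference operators $\partial_s$ act on both sides of $\chi$, and $\chi$ commutes with them. They satisfy $\partial_s^2=0$ and
$$\partial_s(ab)=\partial_s(a)\,b+s(a)\,\partial_s(b).\tag{4}$$
Every nonzero homogeneous cohomology class, integral or modular, is sent to a nonzero constant by some product of the $\partial_s$. This is seen in the Schubert basis. In particular, $\chi$ kills invariants of positive degree. The ideal $I$ is stable under $\partial_\alpha=(1-s_\alpha)/\alpha$ for every real root $\alpha$.

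**Step 1: the element.** The tensor $\sum_i\varpi_i\otimes\alpha_i$ is $W$-invariant. Hence
$$q=\sum_i\varpi_i\alpha_i\ \text{ is invariant},\qquad f=\sum_i\varpi_i^{\ell}\alpha_i\ \text{ is invariant modulo }\ell.$$
Let $L_i$ be the line bundle with first Chern class $\varpi_i$. In $K^0(\check{\mathcal B}_Y)\otimes\mathbb Z_{(\ell)}$, put
$$y_i=\sum_{k=1}^{\ell-1}\frac{(-1)^{k-1}}{k}(L_i-1)^k,\qquad\xi=\sum_{i,j}a_{ij}\,y_iy_j.$$
Up to terms of higher degree,
$$\operatorname{ch}(y_i)=\varpi_i-\varpi_i^\ell/\ell,\qquad\operatorname{ch}(\xi)=\chi(q)-2\chi(f)/\ell.$$
We have $\chi(q)=0$, and the lowest component of the Chern character is the leading term [AH]. So $\chi(f)/\ell$ is $\ell$-integral. Let $z\in H_{\ell+1}$ be its reduction. The image of $\xi$ in $K_Y$ lies in $\mathfrak m^2\cap F^{\ell+1}$ and has class $-2z$ in degree $\ell+1$. It remains to prove that $z\notin H_+^2$.

Since $f$ is invariant modulo $\ell$ and $\alpha_s\not\equiv0\pmod\ell$, the polynomial $\partial_sf$ is divisible by $\ell$. Hence
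$$\partial_sz\in C\quad\text{for all }s.\tag{5}$$

**Step 2: $z\notin C$.** Let $\delta$ be the primitive positive imaginary root of the affine subdiagram. Let $\gamma$ be the negative of the simple root at the new vertex. Then $(\gamma,\delta)=1$ and $\gamma\perp\Phi$. As $\operatorname{rank}\Phi\ge3$, we can choose orthogonal roots $\beta,\eta\in\Phi$.

The element $t=(s_{\delta-\beta}s_\beta)^\ell$ acts on $\Lambda$ by
$$t\lambda=\lambda+\ell N\lambda-\ell^2(\lambda,\delta)\,\delta,\qquad\text{where } N\lambda=(\lambda,\delta)\beta-(\lambda,\beta)\delta.$$
So $t$ acts trivially on $C$. Extend $N$ to a derivation of $\operatorname{Sym}\Lambda$. Then $tf-f\equiv\ell Nf\pmod{\ell^2}$, so $tz-z=\chi(Nf)$ in $H$. Modulo $\ell$,
$$Nf\equiv\sum_i\varpi_i^\ell\,N\alpha_i\equiv\beta\delta^\ell-\delta\beta^\ell.$$
It suffices to show that this polynomial is not in $I$. If it were, then $I$ would contain
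$$\partial_\beta\partial_\gamma(\beta\delta^\ell-\delta\beta^\ell)=\partial_\beta(\beta\gamma^{\ell-1}-\beta^\ell)=2(\gamma^{\ell-1}-\beta^{\ell-1}).$$

Put $\eta_j=\delta-\eta$ for odd $j$, and $\eta_j=\eta$ for even $j$. Set $\gamma_0=\gamma$ and $\gamma_j=s_{\eta_j}\gamma_{j-1}$. Then $\gamma_{j-1}-\gamma_j=j\eta_j$, and $s_{\eta_j}$ permutes $\gamma_0,\dots,\gamma_{j-2}$. Writing $h_k$ for the complete symmetric polynomial, induction on $j$ gives
$$\partial_{\eta_j}\cdots\partial_{\eta_1}(\gamma^m)=j!\;h_{m-j}(\gamma_0,\dots,\gamma_j).$$
These operators kill $\beta^{\ell-1}$. Taking $j=m=\ell-1$, we find that $I$ contains the nonzero constant $2(\ell-1)!$, which is absurd.

**Step 3: $z\notin H_+^2$.** We use a version of a freeness argument of Kac [Ka2].

**Lemma 6.1.** *Let $\mathsf A$ be $C$ or $H$. Let $M$ be a nonnegatively graded $\mathsf A$-module, finite-dimensional in each degree. Suppose that $M$ has $\mathbb F$-linear operators $\partial_s$ of degree $-1$ satisfying (4) for $a\in\mathsf A$ and $b\in M$. If a nonzero homogeneous $m\in M$ is killed by all $\partial_s$, then $m\notin\mathsf A_+M$.*

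*Proof.* By (4), the annihilator of $m$ is a proper graded ideal stable under all $\partial_s$. It is therefore zero. So $\mathsf Am$ is a free submodule, and it is stable under the $\partial_s$.

The quotient $M/\mathsf Am$ satisfies the hypotheses on $M$, and its elements of lowest degree are killed by all $\partial_s$. Iterating with such elements extends $m$ to a homogeneous $\mathsf A$-basis of $M$. ∎

First apply the lemma to the $C$-module $H/C$. By (5) and Step 2, we get $z\notin C_+H$.

The derivation $H\to H/C_+H$ given by $h\mapsto\deg(h)\,h$ kills $C$. It sends $z$ to $(\ell+1)z\neq0$. So $dz\ne0$ in the module of Kähler differentials $\Omega_{H/C}$.

Let $H^s$ and $C^s$ denote the kernels of $\partial_s$. We have $H=H^s\oplus\varpi_sH^s$ and $C=C^s\oplus\varpi_sC^s$. Hence $H=C\otimes_{C^s}H^s$, and
$$\Omega_{H/C}=H\otimes_{H^s}\Omega_{H^s/C^s}.$$
Let $\partial_s$ act on this module through the first factor. It satisfies (4). It also commutes with $d$, since $d(a+\varpi_sb)=da+\varpi_s\,db$ for $a,b\in H^s$.

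By (5), all $\partial_s$ kill $dz$. Lemma 6.1 gives $dz\notin H_+\Omega_{H/C}$, and therefore $z\notin H_+^2$. This completes the proof of Theorem B. ∎
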